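# Brownian motion determines its loop-erasure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lawler, Schramm and Werner asked whether, in the joint scaling limit of a planar random walk and its loop-erasure, the SLE₂ curve is a deterministic function of the Brownian motion. We prove that it is. The same holds in dimension three, and more generally for diffusions with sub-Gaussian heat kernel bounds and spectral dimension in $[2,4)$ that arise as limits of Markov chains under mild conditions. Whenever such chains converge to the diffusion in probability, their loop-erasures converge in probability, to a simple curve that does not depend on the chains.

## 1. Introduction

Write $\mathrm{LE}$ for chronological loop-erasure.

### Previous results

In the plane, loop-erased random walk converges to SLE₂ (Lawler–Schramm–Werner [LSW]). Yadin and Yehudayoff [YY] extended this to general planar graphs. Kozma [K] proved that the scaling limit exists on $\mathbb Z^3$. Cao [Cao] constructed it on resistance spaces, where the diffusion hits points, and asked for an extension beyond that case.

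Zhan [Z] coupled planar Brownian motion with a loop-erasure of it. Sapozhnikov and Shiraishi [SS] decomposed the Brownian trace into the limit curve and loops. Berestycki and Sauzedde [BS] proved that the planar walk and its loop-erasure converge jointly in law. Cai [Cai] and Cai–Li–Shiraishi [CLS] showed that the decomposition of [SS] characterizes the law of the curve.

These results concern laws. It was asked in [LSW] whether the limit curve is a function of the Brownian path. In [CLS], the pathwise problem is listed as open in dimensions two and three. We answer the question of [LSW] affirmatively, in a setting that also addresses Cao's.

### Setting

Let $(M,d)$ be a compact connected metric space of diameter at most $1$, with closed balls $D(x,r)$. Let $\mu$ be a probability measure with $\mu(D(x,r))\asymp r^\alpha$ for $r\le1$. Let $B$ be a conservative $\mu$-symmetric diffusion with a continuous heat kernel $p_t(x,y)$. We assume that for $t\le1$ the kernel has upper and lower bounds of the form
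$$
C\,t^{-\alpha/\beta}\exp\big(-c\,(d(x,y)^\beta/t)^{1/(\beta-1)}\big),\qquad 2\le\beta\le\alpha<2\beta .
$$
In this range points are polar but paths intersect. Brownian motion on a flat torus of dimension two or three is the main example.

Let $X^n$ be irreducible continuous-time Markov chains on finite sets $V_n\subset M$, reversible for probability measures $\mu_n$. Put $p^n_t(x,y)=P_x(X^n_t=y)/\mu_n(y)$. The sequence is **admissible** if:

* **(A1)** $\mu_n\to\mu$ weakly, and $\max_{x,y}|p^n_t(x,y)-p_t(x,y)|\to0$ locally uniformly in $t>0$.
* **(A2)** For some $a<2$ and $C$, we have $p^n_t\le Ct^{-a}$ for all $n$ and $t\le1$.
* **(A3)** For each $r>0$ there is $C_r$ such that $P_x(\sup_{s\le t}d(x,X^n_s)\ge r)\le C_rt^2$ for all $x,t$ and all large $n$.

We regard finite paths as step functions and compare curves in the uniform distance modulo increasing reparametrization. We write $d_H$ for the Hausdorff distance between traces.

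**Theorem 1.1.** *Assume that an admissible sequence exists. Start $B$ at $o\in M$, and let $T=T(B)\in(0,\infty)$ be a Borel function of the path with $B_T\notin B[0,T)$ almost surely. There is a Borel map $\Lambda_T$ from paths to simple curves with the following property.*

*Let $X^n$ be any admissible sequence, started at points $o_n\to o$ and coupled in any way with $B$ and with random times $T_n$. If $X^n\to B$ locally uniformly and $T_n\to T$, both in probability, then*
$$
\mathrm{LE}(X^n[0,T_n])\longrightarrow\Lambda_T(B)\quad\text{in probability.}
$$

Finite exit times from open neighbourhoods of $o$ satisfy the condition on $T$. So do deterministic times, because points are polar.

**Corollary 1.2.** *Let $B$ be Brownian motion in $\mathbb R^2$ or $\mathbb R^3$, stopped on leaving a bounded Lipschitz domain. Let $S^n$ be rescaled simple random walk, stopped likewise. There is a Borel map $\Lambda$ such that $(S^n,\mathrm{LE}(S^n))$ converges in law to $(B,\Lambda(B))$. Thus SLE₂ in the couplings of [LSW, BS], and Kozma's curve in dimension three, are functions of the Brownian motion.*

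*The same $\Lambda$ serves for every irreducible symmetric finite-range walk with isotropic covariance on any lattice.*

*Proof.* Place a scaled copy of the domain in the unit torus. After a linear distortion tending to the identity, the rescaled lattice is periodic. Running the walk in continuous time does not change its loop-erasure. Conditions (A1)–(A3) follow from the local central limit theorem and standard on-diagonal and tail bounds. Under a Skorokhod coupling the exit times converge, by the exterior cone condition. Apply Theorem 1.1. ∎

The proof of Theorem 1.1 uses neither SLE nor any known convergence theorem for loop-erased walk. We do not claim that $\Lambda(B)$ is the only curve satisfying a deterministic definition of loop-erasure such as that of [Z].

### Method

We convert one chain into another, one short time block at a time. An exact formula for two branches of the last-exit tree (§2) reduces the total influence of the blocks to potential theory in the complement of the loop-erasure. A hitting estimate (§4) then shows that this total influence tends to zero (§6).

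The interpolation is in the spirit of Kozma's hybrid graphs. We also use the switching argument of Lyons–Peres–Schramm [LPS] and Schramm's quasi-loop argument [S]. Hitting estimates like ours were proved for $\mathbb Z^3$ in [K, SS].

## 2. Two branches of the last-exit tree

The loop-erasure of a finite path is obtained by starting at its first vertex and following, at each vertex, the edge by which the path last leaves it.

Let $U$ be a finite set and $\partial$ an extra point. Let $q(x,y)\ge0$, for $x\in U$ and $y\in U\cup\{\partial\}$, have spectral radius less than one on $U$. The weight of a path or edge set is the product of its $q$-values. Put
$$
g_U=(I-q|_U)^{-1},\qquad u_U(x,y)=\frac{g_U(x,y)}{g_U(y,y)},\qquad g_U[S]=\det\big(g_U(x,y)\big)_{x,y\in S}.
$$
So $u_U(x,y)$ is the weight of paths from $x$ stopped at their first visit to $y$. The Schur complement formula gives
$$
g_U[S]=g_U(x,x)\,g_{U\setminus x}[S\setminus x],\qquad x\in S. \tag{1}
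$$

A **fork** $F$ with ends $x,y$ is the union of two self-avoiding paths, from $x$ and from $y$ to $\partial$, that coincide from their first common vertex $w\in U$ onward. We allow $w=x$ or $w=y$. A path ending at $\partial$ **realizes** $F$ if it visits every vertex of $F\cap U$ and leaves each for the last time along $F$. Write $g_U[F]=g_U[F\cap U]$.

**Lemma 2.1.** *The paths from $x$ that realize $F$ have total weight $q(F)\,g_U[F]\,u_U(w,y)$. If each is counted once for every visit to $y$, the total is $q(F)\,g_U[F]\,g_U(w,y)$.*

Related identities appear in [F, HLT].

*Proof.* If $w=y$, then $F$ is a single path from $x$. Decompose at successive last exits and use (1). If $w=x$, decompose at the first visit to $y$ and use the previous case.

Otherwise we use induction on the size of $F$. The first vertex of $F$ to be left for the last time is $x$ or $y$, since every other vertex is visited just after the last exit from a predecessor.

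If it is $x$, the path consists of a loop at $x$, the edge of $F$ out of $x$, and a path in $U\setminus x$ realizing $F\setminus x$. By induction and (1), these paths have weight $q(F)g_U[F]\,u_{U\setminus x}(w,y)$. If it is $y$, the same argument gives $q(F)g_U[F]\,u_U(x,y)\,u_{U\setminus y}(w,x)$. The first claim follows from
$$
u_{U\setminus x}(w,y)+u_{U\setminus y}(w,x)\,u_U(x,y)=u_U(w,y).
$$

For the second claim, add a vertex $y^*$ with $q(y,y^*)=\eta$ and $q(y^*,y)=1$. Apply the first claim to $F\cup\{y^*\to y\}$ and compare coefficients of $\eta$. ∎

Now let $X,Y$ be independent copies of a finite continuous-time chain. Throughout the paper, each copy has its own independent mean-one exponential time $\tau$. Let $H_A\ge0$ be the hitting time of $A$, and put
$$
G_A(x,y)=E_x\int_0^{H_A\wedge\tau}1_{\{Y_t=y\}}\,dt,\qquad G=G_\emptyset,\qquad \gamma=\mathrm{LE}(X[0,\tau]).
$$

**Corollary 2.2.** *Fix a state $y$ and a set $A\ni y$. On the event that $\gamma$ meets $A$, let $\xi$ be the part of $\gamma$ strictly before its first vertex in $A$. On that event, for $f\ge0$,*
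$$
\begin{aligned}
&E\Big[\int_0^\tau 1_{\{X_s=y,\ X[s,\tau]\cap\xi=\emptyset\}}\,f(\mathrm{LE}(X[s,\tau]))\,ds\ \Big|\ \gamma\Big]\\
&\qquad=E_y\Big[f\big(\mathrm{LE}(Y[0,H_\gamma])\oplus\gamma[w,\mathrm{end}]\big)\,G_\xi(w,y);\ H_\gamma<\tau\Big],
\end{aligned}
$$
*where $w=Y(H_\gamma)$ and $\oplus$ denotes concatenation.*

*Proof.* Use the jump chain, with killing represented by a jump to $\partial$. Fix $\xi$ and the next vertex $v$ of $\gamma$. After its last exit from $\xi$, the walk is an arbitrary path from $v$ to $\partial$ in the complement $U$ of $\xi$, with probability proportional to its weight. The visits counted on the left are exactly the visits of this path to $y$.

Apply Lemma 2.1 to the forks consisting of $\gamma_1=\gamma[v,\partial]$ and a branch $\gamma_2$ from $y$ to $w\in\gamma_1$. By (1),
$$
q(F)g_U[F]=q(\gamma_1)g_U[\gamma_1]\cdot q(\gamma_2)g_{U\setminus\gamma_1}[\gamma_2\setminus w].
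$$
The first factor cancels when we condition on $\gamma$. The second is $P_y(H_\gamma<\tau,\ \mathrm{LE}(Y[0,H_\gamma])=\gamma_2)$. Multiplying $g_U(w,y)$ by the mean holding time at $y$ gives $G_\xi(w,y)$. ∎

## 3. Mixing two chains

Fix two admissible sequences. Regard their state spaces $V^0_n,V^1_n$ as disjoint, and let $\mu^0_n,\mu^1_n$ be their reversible measures. By (A3), the maximal jump lengths tend to zero.

There are couplings $\pi_n$ of $\mu^0_n$ and $\mu^1_n$ supported on pairs at distance $o(1)$. To see this, fix $r>0$ and write $A^r$ for the $r$-neighbourhood of a nonempty set $A$. By connectedness, either $A^{2r}=M$ or $A^{2r}\setminus A^r$ contains a ball of radius $r/3$. Convergence in the Prokhorov metric then gives $\mu^0_n(A)\le\mu^1_n(A^{3r})$ for all $A$, once $n$ is large. Hall's marriage theorem, in its weighted form, gives the coupling.

The **mixed chain** with parameters $h>0$ and $p\in[0,1]$ lives on $V^0_n\sqcup V^1_n$. A Poisson clock of rate $1/h$ cuts time into **blocks**. Each block independently has type $1$ with probability $p$, and type $0$ otherwise. During a block of type $i$ the process runs as chain $i$. When the type changes, it jumps to a partner of its current state, drawn from the conditional law under $\pi_n$. A specified starting state fixes the first type.

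This is a Markov chain, reversible for $m=(1-p)\mu^0_n+p\mu^1_n$. We discard states of zero $m$-measure. Let $P_t$ be its transition matrix, and put
$$
\bar\mu=\mu^0_n+\mu^1_n,\qquad k_t=\max_{x,y}P_t(x,y)/\bar\mu(y).
$$
Unless stated otherwise, $X,Y,W$ in §§3–6 are independent mixed chains.

**Conventions.** A small $\theta\in(0,1)$ will be chosen last. Put
$$
h=\varepsilon^{\beta+\theta},\qquad \ell=\log(1/\varepsilon).
$$
Estimates are asserted for small $\varepsilon$ and $n\ge n_0(\varepsilon)$, uniformly in starting states and in $p\in\{0,1\}\cup[h^2,1-h^2]$. The constants $c,C$ do not depend on $\theta$, though the threshold for $\varepsilon$ may.

We write $A\lesssim A'$ for $A\le\varepsilon^{-C\theta}A'$ with $C=C(\alpha,\beta)$. **Negligible** means $O(\varepsilon^K)$ with $K$ as large as needed. We only take square roots of such terms or multiply them by powers of $1/\varepsilon$ bounded in terms of $\alpha,\beta$. So one initial choice $K=K(\alpha,\beta)$ suffices.

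The **loop measure** of the killed chain is $\int_0^\infty e^{-t}t^{-1}\sum_xP_x(\,\cdot\,;Y_t=x)\,dt$, on nonconstant loops.

**Lemma 3.1.** *Let $\varepsilon^2\le r\le1$ and $\varepsilon^{2\beta}\le t\le1$.*

* *(a) $P_x(\sup_{s\le t}d(x,Y_s)\ge r)\le C_j(t/r^\beta)^j$ for each fixed $j$.*
* *(b) If $t\ge\varepsilon^{\beta+\theta/2}$, then $P_t(x,y)\le Ct^{-\alpha/\beta}m(y)$. If also $d(x,y)\le4t^{1/\beta}$, then $P_t(x,y)\ge ct^{-\alpha/\beta}m(y)$.*
* *(c) $\int_0^tsk_s\,ds\le Ct^{2-\alpha/\beta}$.*
* *(d) $G(x,D(z,r))\le C\ell r^\beta$.*
* *(e) $G(x,y)\le C\ell r^{\beta-\alpha}m(y)$ if $d(x,y)\ge r\ge\varepsilon$.*
* *(f) Put $r_z(x)=\max(d(x,z),\varepsilon)/100$. The loops that reach distance $r_z(x)$ from their root $x$ have mass at most $C\ell$.*

*Proof.* Fix $\varepsilon$, and condition on the rings of the clock and the types. On pairs of partners, a block of type $i$ and length $s$ acts by a symmetric Markov kernel, with density $p^{i,n}_s$ with respect to $\pi_n$. The density of a product of such kernels is bounded by the supremum of any factor. Applying (A2) to the longest block and averaging gives $k_t\le C_h(t\wedge1)^{-a}$.

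By (A1) and the Chapman–Kolmogorov equation, locally uniformly in $t>0$,
$$
\frac{P_t(x,y)}{\bar\mu(y)}=\Big((1-e^{-t/h})\frac{m(y)}{\bar\mu(y)}+e^{-t/h}1_{\{x,y\text{ of the same type}\}}\Big)p_t(x,y)+o(1). \tag{2}
$$
Two rings occur by time $t$ with probability at most $(t/h)^2$. Hence the mixed chain satisfies (A3), with a constant depending on $h$. By (2) and Aldous's tightness criterion, it converges weakly to $B$, uniformly in $p$ and the starting state.

Now (a) and (d) follow from the corresponding standard bounds for $B$. Parts (b) and (c) follow from (2), the bound $\bar\mu\le h^{-2}m$, and dominated convergence.

For (e), splitting at time $t/2$ and reversing one half gives $P_t(x,y)\le C_{h,r}t^{2-a}m(y)$ for $t\le1$. So we may integrate (2). The term containing $e^{-t/h}$ is negligible because $r^\beta/h\ge\varepsilon^{-\theta}$. The other term gives the stated bound.

For (f), the same splitting bounds the mass by
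$$
2\int_0^\infty \frac{e^{-t}}t\,k_{t/2}\sum_x\bar\mu(x)\,P_x\Big(\sup_{s\le t/2}d(x,Y_s)\ge r_z(x)\Big)dt .
$$
Near zero the integrand is at most $C_\varepsilon t^{1-a}$. The upper limit in $n$ is therefore at most
$$
C\int_0^\infty \frac{e^{-t}}t\,(t\wedge1)^{-\alpha/\beta}\int_M\min\big(1,t/r_z(x)^\beta\big)^2\mu(dx)\,dt .
$$
Since $\alpha<2\beta$, the inner integral is at most $C\min(1,t^{\alpha/\beta},t^2\varepsilon^{\alpha-2\beta})$. This gives $C\ell$. ∎

Call a trajectory **tame** if $\tau\le\ell^2$ and the following hold on $[0,\tau+1]$:

* for every $r\in[\varepsilon,1]$, it moves at most $r/10$ in any time interval of length $r^\beta\varepsilon^{\theta/2}$;
* all blocks have length at most $\varepsilon^{\beta+\theta/2}/2$;
* every interval of length $h$ contains at most $\varepsilon^{-\theta}$ rings.

By (a), Poisson tails and union bounds, a trajectory is tame outside a negligible event.

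## 4. Initial segments of the loop-erasure are hittable

In the next two lemmas, $X$ starts at $x$, the path $\eta$ is any self-avoiding path ending at $x$, and $\eta_s=\mathrm{LE}(\eta\oplus X[0,s])$. An initial segment of $\eta_s$ persists as long as $X$ avoids its non-final vertices.

**Lemma 4.1.** *Let $\varepsilon^{\beta+\theta/2}\le t\le1/3$. Let $\zeta$ be the longest common initial segment of the paths $\eta_s$, $t\le s\le2t$. Start $W$ from $m$. With probability at least $1/32$,*
$$
P\big(W[0,t]\text{ meets }X[0,t],\ W[0,3t]\text{ meets }\zeta\ \big|\ X\big)\ge c_1t^{\alpha/\beta}.
$$

*Proof.* Put
$$
N=\int_0^t\!\!\int_0^t\frac{1_{\{X_s=W_u\}}}{\bar\mu(X_s)}\,ds\,du .
$$
Then $E[N\mid X]=t\int_0^t m(X_s)/\bar\mu(X_s)\,ds\le t^2$. After the first ring the integrand has mean $p^2+(1-p)^2\ge1/2$, so $EN\ge t^2/4$.

In $EN^2$, let the two $X$-times differ by $s$ and the two $W$-times by $u$. By reversibility the expected integrand is at most
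$$
\max_y\sum_{y'}\frac{P_s(y,y')P_u(y,y')}{\bar\mu(y')}\le k_{s\vee u}.
$$
Thus $EN^2\le Ct^{4-\alpha/\beta}$ by Lemma 3.1(c).

Following [LPS], call an intersection $X_s=W_u$ *favourable* if the first vertex along $\eta_s$ that lies in $W[u,u+2t]$ comes no later than the first that lies in $X[s,s+2t]$. Given the two pasts, these two futures are independent and identically distributed. So an intersection is favourable with conditional probability at least $1/2$. If it is, the segment of $\eta_s$ up to that vertex persists through time $2t$, and $W[0,3t]$ meets $\zeta$.

Let $N'\le N$ be the favourable part of the integral. Then $EN'\ge t^2/8$, so $E[N'\mid X]\ge t^2/16$ with probability at least $1/16$. Also $E[N^2\mid X]\le32EN^2$ outside an event of probability $1/32$. Apply the second moment inequality conditionally on $X$. ∎

Call a path $\xi$ **$c$-thick at $(x,\rho)$** if, from every state in $D(x,3\rho)$, the chain hits $\xi\cap D(x,\rho/4)$ by time $2\rho^\beta$ with probability at least $c$.

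**Lemma 4.2.** *For every $\delta>0$ there is $c_2>0$ with the following property. Let $\varepsilon\le\rho\le1/\ell$, and let $\sigma$ be the exit time of $X$ from $D(x,\rho/4)$. With probability at least $1-\delta$, there is a time $s$ with $X[0,s]\subset D(x,\rho/10)$ such that the paths $\eta_{s'}$, $s\le s'<\sigma$, share an initial segment that is $c_2$-thick at $(x,\rho)$.*

*Proof.* Choose $N$ with $(31/32)^N\le\delta/4$. Put $t=\omega\rho^\beta$, with $\omega<1/3$ a small constant. By Lemma 3.1(a), we can ensure that $X[0,2Nt]\subset D(x,\rho/10)$ outside an event of probability $\delta/4$.

Summing the same bound over dyadic annuli shows that a stationary $W[0,3t]$ meets both $D(x,\rho/10)$ and the complement of $D(x,\rho/4)$ with probability at most $C\rho^\alpha\omega^2$. Since $\alpha<2\beta$, we can also ensure that this is at most $c_1t^{\alpha/\beta}/2$. Finally, by Lemma 3.1(b), choose a constant $L$ with $P(\sigma>Lt)\le\delta/4$.

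Define
$$
\kappa(A)=t^{-\alpha/\beta}P_m\big(H_A\le3t,\ W[0,H_A]\subset D(x,\rho/4)\big).
$$
Apply Lemma 3.1(b) at the times $t,2t,\dots,Lt$. It shows that, from any state, the chain visits a fixed set $A$ during $[t,Lt]$ and before leaving $D(x,\rho/4)$ with probability at most $CL\kappa(A)$.

Choose $0<\kappa_0\le c_1/2$ with $NCL\kappa_0\le\delta/4$. For $0\le i<N$, put $s_i=(2i+1)t$. Let $\xi_i$ be the shortest initial segment of $\eta_{s_i}$ with $\kappa(\xi_i)\ge\kappa_0$, if there is one. Its set of non-final vertices has $\kappa<\kappa_0$. So, outside an event of probability $\delta/4$, for every $i$ the walk avoids these vertices during $[s_i+t,\sigma\wedge Lt)$.

Apply Lemma 4.1 successively on the intervals $[2it,2(i+1)t]$. Outside an event of probability $\delta/4$, its conclusion holds for some $i$. Off the four exceptional events, the corresponding $\zeta$ has $\kappa(\zeta)\ge c_1/2$. Hence $\xi_i$ exists and persists during $[s_i,s_i+t]$, and then during $[s_i+t,\sigma)$.

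The lower bound in Lemma 3.1(b), at time $\rho^\beta$, shows that $\xi_i$ is $c\,\omega^{\alpha/\beta}\kappa_0$-thick. ∎

We will use the loop-soup description of the erased loops ([LL, Ch. 9], [LJ, Ch. 8]). The sequence of states of $X[0,\tau]$ can be constructed from $\gamma=(\gamma_0,\gamma_1,\dots)$ and an independent Poisson process of loops whose intensity is the loop measure. In this construction, the loop erased at $\gamma_i$ is a concatenation of the Poisson loops that visit $\gamma_i$ and avoid $\gamma_0,\dots,\gamma_{i-1}$.

**Proposition 4.3.** *For each $\varphi\in(0,1)$ there is $c(\varphi)>0$, independent of $\theta$, such that outside a negligible event every initial segment $\xi$ of $\gamma$ has the following property. If $r\ge\varepsilon$, $d(y,\xi)\le r$ and $\xi\not\subset D(y,r\varepsilon^{-\varphi})$, then*
$$
P_y\big(Y\text{ leaves }D(y,r\varepsilon^{-\varphi})\text{ before hitting }\xi\setminus D(y,r)\big)\le\varepsilon^{c(\varphi)} .
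$$

Here $Y$ is not killed. We call a path with this property **$\varphi$-hittable**.

*Proof.* Put $J=\lfloor\varphi\ell/10\rfloor$. Fix $z$ in an $\varepsilon$-net of $M$ and a dyadic $r'\ge\varepsilon$. Put $\rho_j=4^{j+1}r'$, and suppose that $\rho_J\le1/\ell$. The $j$th *shell* is $\{x:|d(x,z)-\rho_j|\le\rho_j/100\}$.

A path *crosses* if it has a vertex within $2r'$ of $z$ and a vertex at distance at least $2\rho_J$. An index $j\in\{1,\dots,J\}$ is *thick* for the path if the path is $c_2$-thick at $(x,\rho_j)$ for some $x$ in the $j$th shell. Here $c_2=c_2(\delta)$, and $\delta$ is chosen below. Let $\mathcal E$ be the event that some crossing initial segment of $\gamma$ has fewer than $J/2$ thick indices.

*Step 1: few scales are defective.* Let $S_j$ be the first visit of $X$ to the $j$th shell. Let $\sigma_j$ be its subsequent exit from $D(X_{S_j},\rho_j/4)$. Call $j$ *defective* if the conclusion of Lemma 4.2 fails on $[S_j,\sigma_j]$, with $\eta=\mathrm{LE}(X[0,S_j])$.

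These time intervals are disjoint. By the strong Markov property, applied in their order of occurrence, any $k$ specified indices are all defective with probability at most $\delta^k$. So at least $J/2$ are defective with probability at most $2^J\delta^{J/2}$.

*Step 2: excluding later erasure.* Call a Poisson loop *forbidden* if, for some $j$, it meets $D(z,3\rho_j)$ and has diameter at least $\rho_j/16$. By Lemma 3.1(f), the event $\mathcal N$ that there is no forbidden loop has probability at least $\varepsilon^C$. It is independent of $\gamma$, and $C$ does not depend on $\delta$.

Suppose that $\mathcal N$ holds, that $\xi$ is a crossing initial segment of $\gamma$, and that $j$ is not defective. We have $\xi=\mathrm{LE}(X[0,u])$ for some $u<\tau$. Since $\xi$ crosses, $u\ge\sigma_j$.

If the thick segment from Lemma 4.2 were destroyed during $[\sigma_j,\tau]$, one erased loop would contain both $X_{\sigma_j}$ and a point of $D(X_{S_j},\rho_j/10)$. These points are more than $\rho_j/8$ apart. The Poisson loops making up that erased loop share a vertex, so one of them would be forbidden. Hence the thick segment persists, and $j$ is thick for $\xi$.

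It follows that $P(\mathcal E)\,\varepsilon^C\le P(\mathcal E\cap\mathcal N)\le2^J\delta^{J/2}$. Choose $\delta$ so small that $P(\mathcal E)$ is negligible, and take a union bound over $z$ and $r'$.

*Step 3: hitting.* Given $y,r,\xi$ as in the statement, choose $z$ within $\varepsilon$ of $y$ and $r'\in[r,2r]$. Put $R=r\varepsilon^{-\varphi}<1$. Then $\rho_J\le R\varepsilon^{\varphi/2}$, so $\xi$ crosses and has at least $J/2$ thick indices.

By Lemma 3.1(a), there is a constant $Q$ such that the following holds for each thick $j$. After first leaving $D(z,\rho_j)$, the chain $Y$ hits $\xi\setminus D(y,r)$ before leaving $D(z,\rho_{j+Q})$ with probability at least $c_2/2$. All these balls lie in $D(y,R)$.

Use thick indices spaced at least $Q$ apart. The probability in the statement is then at most $(1-c_2/2)^{J/(2Q)}\le\varepsilon^{c(\varphi)}$. ∎

## 5. Regularity of the loop-erasure

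**Lemma 5.1.** *Let $\xi$ be $\theta$-hittable and $r\ge\varepsilon$.*

* *(i) The expected time that $Y$ spends within distance $r$ of $\xi$ before $H_\xi\wedge\tau$ is $\lesssim r^\beta$.*
* *(ii) Outside a negligible event, the points of $Y[0,H_\xi\wedge\tau)$ within distance $r$ of $\xi$ are covered by $\lesssim1$ balls of radius $r$.*

*Proof.* (i) Put $R=r\varepsilon^{-\theta}$. If $\operatorname{diam}\xi\le2R$, use Lemma 3.1(d). Otherwise, whenever $Y$ reaches a state $y$ within $r$ of $\xi$, run it until it leaves $D(y,R)$. Each attempt uses expected time at most $C\ell R^\beta$ before $\tau$, and hits $\xi$ with probability at least $1/2$.

(ii) By the Markov property, the time spent within $2r$ of $\xi$ exceeds $2k$ times its bound from (i) with probability at most $2^{-k}$. So it is $\lesssim r^\beta$ outside a negligible event. A tame path that visits $N$ of the points in question, at mutual distances greater than $r$, spends time at least $(N-1)r^\beta\varepsilon^{\theta/2}$ there. ∎

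Choose positive constants $a_1$ and then $a_2$ with
$$
a_1\le\min\Big(\frac14,\frac{c(1/4)}{2\alpha}\Big),\qquad a_2\le\frac{\min(a_1,\,c(a_1/2))}{10\beta}.
$$
Put $r_1=\varepsilon^{a_1}$ and $r_2=\varepsilon^{a_2}$. An **$(r,R)$-quasi-loop** is a subpath of diameter greater than $R$ whose endpoints are within distance $r$.

Call $\gamma$ **regular** if:

* **(R1)** All its initial segments are $\varphi$-hittable for $\varphi\in\{\theta,1/4,a_1/2,a_2/4\}$.
* **(R2)** For every initial segment $\xi$ and $r\ge\varepsilon$, the vertices of $\gamma\setminus\xi$ within distance $r$ of $\xi$ are covered by $\lesssim1$ balls of radius $r$.
* **(R3)** For every $z$, $E[\int_0^\tau1_{\{X_s\in D(z,\varepsilon)\}}ds\mid\gamma]\lesssim\varepsilon^\beta$.

Call $\gamma$ **good** if it is regular, has diameter greater than $2\sqrt{r_2}$, and has no $(4r_1,r_2)$-quasi-loop.

**Lemma 5.2.** *The path $\gamma$ is regular outside a negligible event. Moreover, $P(\gamma\text{ is not good})\lesssim\varepsilon^c$.*

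*Proof.* (R1) is Proposition 4.3. For (R3), Lemma 3.1(d) and the Markov property bound the $k$th moment of the time spent in $D(z,2\varepsilon)$ by $k!(C\ell\varepsilon^\beta)^k$. Apply Jensen's inequality, Markov's inequality with large $k$, and a union bound over an $\varepsilon$-net.

The remaining claims use one construction. Given $\rho\ge\varepsilon$, take a time grid of mesh $\rho^\beta\varepsilon^{\theta/2}/2$. At a grid time $t$, put $D_t=D(X_t,\rho/10)$. Let $\xi^t$ be $\mathrm{LE}(X[0,t])$ up to its last vertex outside $D_t$. This possibly empty path is known at time $t$.

Suppose $X$ is tame and $\xi$ is a proper initial segment of $\gamma$. Let $t$ be the first grid time after the last exit of $X$ from $\xi$. The tip of $\xi$ lies in $D_t$. If $t\ge\tau$, then $\gamma\setminus\xi\subset D_t$. Otherwise $\mathrm{LE}(X[0,t])$ is $\xi$ followed by vertices in $D_t$. So $\xi^t$ is an initial segment of $\xi$, and
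$$
\xi\setminus\xi^t\subset D_t,\qquad \gamma\setminus\xi\subset D_t\cup X[t,\tau],\qquad X[t,\tau]\cap\xi^t=\emptyset. \tag{3}
$$

For (R2), take $\rho=\varepsilon$. At each grid time at which $\xi^t$ is $\theta$-hittable, apply Lemma 5.1(ii) to the future of $X$, for all dyadic $r$. A union bound and (3) give (R2).

For quasi-loops, take $\rho=r_2$. Suppose $\gamma[v,w]$ is a $(4r_1,r_2)$-quasi-loop, and let $\xi$ end at one of its vertices at distance at least $r_2/2$ from $v$. Then $v,w\notin D_t$. Hence $t<\tau$, $v\in\xi^t$, $w\in X[t,\tau]$, and $\operatorname{diam}\xi^t\ge r_2/4$.

Thus, after time $t$, the walk comes within $4r_1$ of $\xi^t$ and is killed without hitting it. If $\xi^t$ is $(a_1/2)$-hittable and has that diameter, this has conditional probability at most $\varepsilon^{c(a_1/2)}+C\ell r_1^{\beta/2}$. The second term, from Lemma 3.1(d), bounds the chance of being killed before travelling distance $4\sqrt{r_1}$. There are $\lesssim r_2^{-\beta}$ grid times, so the choice of $a_2$ gives a total $\lesssim\varepsilon^c$.

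Finally, $P(d(X_0,X_\tau)\le2\sqrt{r_2})\le C\ell r_2^{\beta/2}$, again by Lemma 3.1(d). ∎

## 6. The total influence of the blocks

Let $\mathcal W$ be the trace of $B[0,\tau]$ started from $\mu$. For nonempty sets define the pseudometric
$$
\Delta(A,A')=\varepsilon^{-1}E\big|\,d(\mathcal W,A)\wedge\varepsilon-d(\mathcal W,A')\wedge\varepsilon\,\big|\le1 .
$$
It does not depend on $n$ or $p$. The integrand is Lipschitz in $\mathcal W$ for $d_H$, uniformly in $A,A'$. So, with negligible error, we may compute $\Delta$ using the trace of any of our stationary mixed chains, killed at $\tau$. We denote this trace by $W$.

If $d(y,\gamma)\le\varepsilon$, let $v_y$ be the first vertex of $\gamma$ in $D(y,\varepsilon)$, and let $\xi_y$ be the part of $\gamma$ strictly before $v_y$. Call a time $s<\tau$ **active** if $d(X_s,\gamma)\le\varepsilon$ and $X[s,\tau]$ avoids $\xi_{X_s}$. Put
$$
\Psi_s=1_{\{s\text{ active}\}}\,\Delta\big(\gamma,\ \xi_{X_s}\cup\mathrm{LE}(X[s,\tau])\big),\qquad
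\Psi_*=\sup_{y\in D(X_\tau,\varepsilon)}\Delta(\gamma,\xi_y\cup\{y\}).
$$
We will see that $\Psi_s$ controls the effect of changing a block just before time $s$.

**Proposition 6.1.** *There is $c_*>0$, independent of $\theta$, such that*
$$
\frac1hE\int_0^\tau\Psi_s\,ds+E\Psi_*\lesssim\varepsilon^{c_*}.
$$

*Proof.* Irregular paths contribute a negligible amount, by the Cauchy–Schwarz inequality. Fix a regular $\gamma$. Define a measure on pairs $(y,Y)$ by
$$
\nu(f)=\frac1h\sum_{y:\,d(y,\gamma)\le\varepsilon}E_y\big[f\,G_{\xi_y}(w,y);\ H_\gamma<\tau\big],\qquad w=Y(H_\gamma).
$$
Corollary 2.2 gives
$$
\frac1hE\Big[\int_0^\tau\Psi_s\,ds\,\Big|\,\gamma\Big]=\nu\big(\Delta(\gamma,\Gamma)\big),\qquad
\Gamma=\xi_y\cup\mathrm{LE}(Y[0,H_\gamma])\cup\gamma[w,\mathrm{end}]. \tag{4}
$$
Thus $\Gamma$ is obtained from $\gamma$ by deleting the *arc* $\gamma[v_y,w)$ and adding the *twig* $\mathrm{LE}(Y[0,H_\gamma])$.

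Put $\varrho=\max_{t\le H_\gamma}d(y,Y_t)$. Let $\nu_\varepsilon$ be the restriction of $\nu$ to $\{\varrho\le2\varepsilon\}$. For $r=2\varepsilon,4\varepsilon,\dots$, let $\nu_r$ be its restriction to $\{r<\varrho\le2r\}$. There are $O(\ell)$ such scales.

**Step 1: local mass.** We claim that, for every scale $r$ and every $z$,
$$
\nu_r\big(y\in D(z,r)\big)\lesssim1. \tag{5}
$$
For $r=\varepsilon$, this follows from Corollary 2.2 and (R3).

For any $r\ge\varepsilon$, let $e_r(y)$ be the probability that $Y$, started at $y$, leaves $D(y,r)$ no later than $H_\gamma\wedge\tau$. Put $A=\{y\in D(z,r):d(y,\gamma)\le\varepsilon\}$ and $t=r^\beta\varepsilon^{\theta/2}$. Up to a negligible error, tameness and reversibility give, for each $s\le t$,
$$
\sum_{y\in A}m(y)e_r(y)\le\sum_{x\in D(z,2r)}m(x)\,P_x(H_\gamma>s,\ Y_s\in A).
$$
Average over $s\in[0,t]$ and apply Lemma 5.1(i) with radius $\varepsilon$. This yields
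$$
\sum_{y\in A}m(y)e_r(y)\lesssim\varepsilon^\beta r^{\alpha-\beta}. \tag{6}
$$
The strong Markov property at the exit from $D(y,r)$ gives
$$
\nu(y\in A,\ \varrho>r)\le\frac1h\sum_{y\in A}e_r(y)\max_{x:\,d(x,y)>r}G_{\xi_y}(x,y). \tag{7}
$$
Now (6), (7) and Lemma 3.1(e) prove (5). In particular $\nu(1)\lesssim\varepsilon^{-\alpha}$, so negligible errors remain negligible after integration against $\nu$.

**Step 2: long twigs are rare.** Suppose $\gamma$ is good. We claim that
$$
\nu(\varrho>r_1)\lesssim\varepsilon^{c(1/4)}r_1^{-\alpha}\le\varepsilon^{c(1/4)/2}. \tag{8}
$$
Put $r_0=2\varepsilon^{3/4}$.

Suppose first that $d(y,\gamma_0)>r_0$. Then $\xi_y$ comes within $2\varepsilon$ of $y$ and is not contained in $D(y,r_0)$. By (R1), the chain from $y$ leaves this ball before hitting $\xi_y$ with probability at most $\varepsilon^{c(1/4)}$. For $d(x,y)>r_1$, reversibility and Lemma 3.1(e) therefore give
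$$
G_{\xi_y}(x,y)=\frac{m(y)}{m(x)}G_{\xi_y}(y,x)\le C\ell\,\varepsilon^{c(1/4)}r_1^{\beta-\alpha}m(y).
$$
Insert this in (7), use (6), and sum over $O(r_1^{-\alpha})$ balls.

If instead $y\in D(\gamma_0,r_0)$, apply hittability of $\gamma$ at the exit from $D(y,r_0)$. This gives $e_{r_1}(y)\le\varepsilon^{c(1/4)}e_{r_0}(y)$. By (6) at radius $r_0$ and Lemma 3.1(e), these $y$ contribute $\lesssim\varepsilon^{c(1/4)}(r_0/r_1)^{\alpha-\beta}\le\varepsilon^{c(1/4)}$. This proves (8).

**Step 3: small changes do not accumulate.** Let $x_W$ be a vertex of $\gamma$ nearest to $W$, chosen by a fixed rule. The integrand defining $\Delta(\gamma,\Gamma)$ vanishes unless one of the following occurs:

* $\mathcal E_1$: $W$ misses $\gamma$ and comes within $\varepsilon$ of the twig.
* $\mathcal E_2$: $x_W$ lies in the arc and within $\varepsilon$ of $W$, and $W$ misses the rest of $\gamma$.

Fix $W$ and a scale $r$. On $\mathcal E_1$, the state $y$ is within $3r$ of a point of $W$ that is within $4r$ of $\gamma$. By Lemma 5.1(ii), outside a negligible set of $W$, all such $y$ lie in $\lesssim1$ balls of radius $r$.

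On $\mathcal E_2$, the initial segment of $\gamma$ ending at $x_W$ contains $v_y$ but not $w$. Also $d(v_y,w)\le3r$ and $d(y,w)\le2r$. By (R2), these $y$ also lie in $\lesssim1$ balls of radius $r$.

Thus (5) gives, outside a negligible set of $W$,
$$
\nu_r(\mathcal E_1\cup\mathcal E_2)\lesssim1. \tag{9}
$$
Integrating over $W$ and summing over scales shows that (4) is $\lesssim1$ for every regular $\gamma$.

Now suppose $\gamma$ is good and $r<r_1$. Then the arc has diameter at most $r_2$. Hence $\mathcal E_1\cup\mathcal E_2$ implies the event
$$
\mathcal E_*=\{d(W,\gamma)\le4r_1,\ \operatorname{diam}(W\cap\gamma)\le r_2\},
$$
where the empty set has diameter zero. This event does not depend on $(y,Y)$.

Let $x$ be the first point of $W$ within $4r_1$ of $\gamma$. Apply $(a_2/4)$-hittability from $x$ with the radii $4r_1$ and $3r_2$. Outside an event of probability $2\varepsilon^{c(a_2/4)}$, the unkilled chain hits $\gamma$ both inside $D(x,r_2)$ and outside $D(x,3r_2)$ before leaving $D(x,\sqrt{r_2})$. Allowing for killing,
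$$
P(\mathcal E_*)\le2\varepsilon^{c(a_2/4)}+C\ell r_2^{\beta/2}. \tag{10}
$$
By (8), (9) and (10), the quantity (4) is $\lesssim\varepsilon^c$ for good $\gamma$.

Finally, let $\gamma$ be good and $y\in D(X_\tau,\varepsilon)$. Then $\gamma\setminus\xi_y$ has diameter at most $r_2$. So the integrand of $\Delta(\gamma,\xi_y\cup\{y\})$ also vanishes off $\mathcal E_*$, and $\Psi_*\lesssim\varepsilon^c$. Lemma 5.2 completes the proof. ∎

### The bridge coupling

Let $s_0=0$, and let $s_1<s_2<\cdots$ be the rings. Run the first chain $X^0$ from $o^0_n$, and put $x^0_j=X^0(s_j)$. For $j\ge1$, draw partners $x^1_j$ independently from $\pi_n(\cdot\mid x^0_j)$, and put $x^1_0=o^1_n$. Both starting points tend to $o$. Construct $X^1$ by joining the points $x^1_j$, at the times $s_j$, with independent bridges of the second chain.

For a sequence of types $e$, let $X^e$ follow $X^{e_j}$ on $[s_{j-1},s_j)$. Given the rings, the first $k$ pairs $(x^0_j,x^1_j)$ have density
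$$
\prod_jp^{0,n}_{s_j-s_{j-1}}(x^0_{j-1},x^0_j)
$$
with respect to $\pi_n^{\otimes k}$. For the mixed chain with types $e$, replace the superscript $0$ by $e_j$ in the $j$th factor. By (A1), the difference of these densities tends to zero uniformly.

So on bounded time intervals, $X^e$ is within $o(1)$ in total variation of the mixed chain with those rings and types. In particular, $X^1$ is asymptotically a copy of the second chain.

**Proposition 6.2.** *In the bridge coupling, put $\gamma^i=\mathrm{LE}(X^i[0,\tau])$, with a common $\tau$. For every $\delta>0$,*
$$
\lim_{h\to0}\limsup_{n\to\infty}P\big(d_H(\gamma^0,\gamma^1)>\delta\big)=0 .
$$

*Proof.* For a block $j$ that starts before $\tau$, define a functional of the trajectory by
$$
\Phi_j=1_{\{\text{not tame}\}}+
\begin{cases}h^{-1}\int_{s_j}^{s_j+h}\Psi_s\,ds,&s_j+h<\tau,\\ \Psi_*,&\text{otherwise.}\end{cases}
$$
Let $X,X'$ be two of the paths $X^e$ that differ only in block $j$, with loop-erasures $\gamma,\gamma'$. We claim that
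$$
\Delta(\gamma,\gamma')\le\Phi_j(X)+\Phi_j(X'). \tag{11}
$$

We may assume both paths are tame. Suppose $s_j+h<\tau$, take $s\in[s_j,s_j+h]$, and put $y=X_s=X'_s$. Both versions of the block, and the state just before it, lie in $D(y,\varepsilon)$. So the two paths have the same last-exit edges at all states outside this ball.

Consequently, either $\gamma=\gamma'$, or both enter the ball after the same segment $\xi_y$. If their common future $X[s,\tau]$ visits $\xi_y$, the loop-erasure from that vertex onward depends only on this future, and again $\gamma=\gamma'$. Otherwise $s$ is active for both paths, with the same comparison set $\xi_y\cup\mathrm{LE}(X[s,\tau])$. The triangle inequality, averaged over $s$, gives (11).

If $s_j+h\ge\tau$, use instead the common comparison set $\xi_y\cup\{y\}$ with $y=x^0_{j-1}$.

Now let $U_j$ be independent uniform variables, and let $X^{(p)}$ have types $1_{\{U_j\le p\}}$. As $p$ increases from $0$ to $1$, the blocks change one at a time. The expected number of blocks is $1+1/h$, so changes with $U_j\notin[h^2,1-h^2]$ contribute at most $4h$. Condition on $U_j=p$ and apply (11). Each value of the $j$th type has probability at least $p(1-p)$, so
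$$
E\Delta(\gamma^0,\gamma^1)\le4h+\int_{h^2}^{1-h^2}E\sum_j\Phi_j(X^{(p)})\,\frac{dp}{p(1-p)} .
$$

For tame paths, $\sum_j\Phi_j\lesssim h^{-1}\int_0^\tau\Psi_s\,ds+\Psi_*$. For all paths, the sum is at most twice the number of blocks. We may therefore replace $X^{(p)}$ by the mixed chain and apply Proposition 6.1. This gives $E\Delta(\gamma^0,\gamma^1)\lesssim\varepsilon^{c_*}$.

We now fix $\theta$ so small that the bound in Lemma 5.2 tends to zero and
$$
E\Delta(\gamma^0,\gamma^1)\le\varepsilon^{c_*/2}. \tag{12}
$$

It remains to pass to $d_H$. Put $b=\min(1,c_*/(4\alpha))$ and $r=\varepsilon^b$. With probability tending to one, $\gamma^0$ is $(b/2)$-hittable for $p=0$ and has diameter greater than $2\sqrt r$. Suppose also that some $x\in\gamma^0$ has $d(x,\gamma^1)>\delta$.

A stationary copy of the first chain starts in $D(x,r)$ with probability at least $cr^\alpha$. It then hits $\gamma^0$ before being killed or travelling farther than $\sqrt r$, with probability at least $1/2$. After that, it is killed before leaving $D(x,\delta/2)$ with probability at least some $c_\delta>0$.

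Hence $\Delta(\gamma^0,\gamma^1)\ge c'_\delta\varepsilon^{c_*/4}$. By (12), the probability of this tends to zero. The same argument with $p=1$ handles points of $\gamma^1$ far from $\gamma^0$. ∎

## 7. Proof of Theorem 1.1

Let $(X^n,T_n)$ be as in the theorem, and put $\gamma_n=\mathrm{LE}(X^n[0,T_n])$.

**Step 1: stability in the terminal time.** For every $\delta>0$ there is $\eta>0$ such that, for large $n$, the following holds with probability at least $1-\delta$:

> The paths $\mathrm{LE}(X^n[0,t])$, $|t-T_n|\le\eta$, share an initial segment that ends in $D(X^n(T_n),\delta)$, and all their remaining vertices lie in that ball.

To prove this, choose $\eta_1$ so that, with high probability, $T>\eta_1$ and $B[T-\eta_1,T+\eta_1]$ has diameter less than $\delta/2$. Since $B_T\notin B[0,T)$, we can then choose $\eta<\eta_1$ so that $B[T-\eta,T+\eta]$ is disjoint from $B[0,T-\eta_1]$ with high probability. These properties pass to $(X^n,T_n)$.

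The first vertex along $\mathrm{LE}(X^n[0,T_n-\eta_1])$ that is visited during $[T_n-\eta_1,t]$ is then the same for all the times $t$ in question. It ends the required segment.

**Step 2: subsequential limits are simple curves.** We first show that, for every $R>0$,
$$
\lim_{r\to0}\limsup_nP(\gamma_n\text{ has an }(r,R)\text{-quasi-loop})=0. \tag{13}
$$
Lemma 5.2 with $p=0$ gives this with $\tau$ in place of $T_n$.

Take $\delta$ small. Since $B_T\notin B[0,T)$, with high probability every $s\le T_n$ with $d(X^n_s,X^n(T_n))\le2\delta$ has $\operatorname{diam}X^n[s,T_n]\le R$. For $r\le\delta$, an $(r,R)$-quasi-loop of $\gamma_n$ must then lie in the common segment of Step 1. So it is present for an interval of terminal times of length $2\eta$. Fubini's theorem and tightness of $T_n$ give (13).

Parametrize $\gamma_n$ by $[0,T_n]$, letting it wait at each vertex while $X^n$ runs the loop erased there. Its oscillation on any time interval is at most that of $X^n$. Hence these functions are tight, with continuous subsequential limits $g$. By (13), $g(s)=g(t)$ forces $g$ to be constant on $[s,t]$. So $g$ represents a simple curve from $o$ to $B_T$.

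Every subsequence therefore has a further subsequence along which $(X^n,T_n,\gamma_n)$ converges in law to $(B,T(B),\gamma)$, with $\gamma$ simple. Let $\mathcal K(B,\cdot)$ be the conditional law of $\gamma$ given $B$.

**Step 3: all these conditional laws are the same point mass.** Take two such subsequences, possibly equal and possibly from different admissible sequences. Let $\mathcal K^0,\mathcal K^1$ be their kernels.

Fix $h$, and construct $X^0,X^1$ by the bridge coupling with rings $\Pi$. Let $\Pi'$ be an independent set of rings. Obtain $X^2$ from $X^1$ by resampling its bridges between the times of $\Pi'$. Up to $o(1)$ in total variation on bounded intervals, this is the bridge coupling of two copies of the second chain, with diagonal $\pi_n$. Two applications of Proposition 6.2 give
$$
\lim_{h\to0}\limsup_n\int_0^\infty e^{-t}P\Big(d_H\big(\mathrm{LE}(X^0[0,t]),\mathrm{LE}(X^2[0,t])\big)>\delta\Big)dt=0. \tag{14}
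$$

The second resampling removes the microscopic dependence between the paths. Condition on $\Pi,\Pi'$, and let $\Pi_h,\Pi'_h$ consist of their points up to the first beyond $1/h$. These two sets are disjoint. By (A1), the joint density of
$$
\mathbf x=(X^0_s)_{s\in\Pi_h},\qquad \mathbf y=(X^2_s)_{s\in\Pi'_h}
$$
with respect to the product of the reversible measures converges uniformly to the joint density of $B$ at these times. Given $\mathbf x,\mathbf y$, the two paths on $[0,1/h]$ consist of independent bridges.

Their joint law thus has a density $J_n(\mathbf x,\mathbf y)$ with respect to two independent chains. Moreover $J_n-J\to0$ uniformly, where $J$ is the joint density for $B$ divided by the product of its two marginal densities. The function $J$ is bounded and continuous.

Weight the product of the laws of the two triples $(X^n,T_n,\gamma_n)$ by $J_n$. This couples the triples, and the paths on $[0,1/h]$ have the law of $(X^0,X^2)$. Let $n\to\infty$ and average over the rings. We obtain a law for $(B,\gamma,\hat B,\hat\gamma)$ with two properties:

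* Given $(B,\hat B)$, the curves $\gamma,\hat\gamma$ are independent with laws $\mathcal K^0(B,\cdot)$ and $\mathcal K^1(\hat B,\cdot)$. This holds because $J$ depends only on the two diffusion paths.
* $B$ and $\hat B$ are copies of the diffusion. They can be coupled with a third copy that agrees with $B$ on $\Pi_h$ and with $\hat B$ on $\Pi'_h$.

By the second property, the locally uniform distance between $B$ and $\hat B$ tends to zero in probability as $h\to0$. Their marginal law is fixed. So by Lusin's theorem, $f(B)$ and $f(\hat B)$ become close in probability for every Borel map $f$ into a separable metric space.

Apply this first to $f=T$. Together with Step 1 and (14), it shows that $d_H(\gamma,\hat\gamma)\to0$ in probability. Indeed, a discrepancy at the two terminal times would persist over an interval of common times whose length does not depend on $h$.

Apply it next to $f=\mathcal K^1$. The first property then gives
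$$
E\iint d_H(\gamma,\hat\gamma)\,\mathcal K^0(B,d\gamma)\,\mathcal K^1(B,d\hat\gamma)=0 .
$$
A simple curve from $o$ is determined by its trace. Hence $\mathcal K^0(B,\cdot)$ and $\mathcal K^1(B,\cdot)$ are almost surely the same point mass. Define $\Lambda_T(B)$ to be its location. It does not depend on the sequence, the subsequence or the coupling.

**Step 4: convergence in probability.** In the original coupling, Steps 2 and 3 show that $(B,\gamma_n)$ converges in law to $(B,\Lambda_T(B))$. The law of $B$ is fixed, so Lusin's theorem shows that $(\Lambda_T(B),\gamma_n)$ converges in law to $(\Lambda_T(B),\Lambda_T(B))$. Therefore $\gamma_n\to\Lambda_T(B)$ in probability. ∎

## References

* [BS] N. Berestycki, I. Sauzedde, *Brownian paths as loop-decorated SLEs*, arXiv:2602.04673.
* [Cai] G. Cai, *The Brownian loop-catcher*, arXiv:2607.18070.
* [CLS] G. Cai, X. Li, D. Shiraishi, *Characterization and scaling limit of three-dimensional loop-erased random walk and random-walk loop-catchers*, arXiv:2610.12047.
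* [Cao] S. Cao, *Scaling limits of loop-erased Markov chains on resistance spaces via a partial loop-erasing procedure*, arXiv:2201.08899.
* [F] S. Fomin, *Loop-erased walks and total positivity*, Trans. Amer. Math. Soc. 353 (2001).
* [HLT] Y. Hu, R. Lyons, P. Tang, *A reverse Aldous–Broder algorithm*, arXiv:1907.10196.
* [K] G. Kozma, *The scaling limit of loop-erased random walk in three dimensions*, Acta Math. 199 (2007).
* [LJ] Y. Le Jan, *Markov Paths, Loops and Fields*, Lecture Notes in Math. 2026, Springer, 2011.
* [LL] G. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.
* [LPS] R. Lyons, Y. Peres, O. Schramm, *Markov chain intersections and the loop-erased walk*, Ann. Inst. H. Poincaré Probab. Statist. 39 (2003).
* [LSW] G. Lawler, O. Schramm, W. Werner, *Conformal invariance of planar loop-erased random walks and uniform spanning trees*, Ann. Probab. 32 (2004).
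* [S] O. Schramm, *Scaling limits of loop-erased random walks and uniform spanning trees*, Israel J. Math. 118 (2000).
* [SS] A. Sapozhnikov, D. Shiraishi, *On Brownian motion, simple paths, and loops*, Probab. Theory Related Fields 172 (2018).
* [YY] A. Yadin, A. Yehudayoff, *Loop-erased random walk and Poisson kernel on planar graphs*, Ann. Probab. 39 (2011).
* [Z] D. Zhan, *Loop-erasure of plane Brownian motion*, arXiv:1001.3189.
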